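\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\M{{\mathbb M}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\I{{\mathcal I}}
\def\K{{\mathcal K}}
\def\U{{\mathcal U}}
\def\OO{{\mathcal O}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\ac{{\rm a}}
\def\op{{\rm o}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dive}{div}
\def\<{\langle}
\def\>{\rangle}
\def\le{\leqslant}
\def\ge{\geqslant}
\numberwithin{equation}{section}

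\begin{document}

\title[From composite quantum dynamics to elasticity]{Separation of scales: From composite quantum dynamics to nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study crystals made of light and heavy quantum degrees of freedom, such as electrons and nuclei, with a coupling of order one. We derive the equations of nonlinear elastodynamics from their Schr\"odinger equation. The stored energy is the ground state energy per cell at clamped heavy variables. If $\eps^2$ is the mass ratio and $L$ the number of cells along a side, the mean square error is $O(\eps+L^{-\theta})$ for any $\theta<1/2$, up to times of order~$L$, with no relation between $\eps$ and~$L$. Macroscopic expectation values are accurate to the same order. The assumptions are static and concern homogeneously strained crystals only. We verify them for lattices of anharmonic oscillators and for weakly interacting band insulators. No noise and no ergodic hypothesis are used. The same estimates hold for the time-dependent Hartree approximation and for its multi-configuration versions of any rank.
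\end{abstract}

\maketitle

\section{Introduction}
We study composite quantum systems with a macroscopic number of degrees of freedom, and ask which classical equation describes them on macroscopic time scales. The typical example is an insulating crystal. Its electrons are fast, its nuclei vibrate slowly, and a sound wave is slower still, by a factor equal to the number of cells that it spans. The accepted description, which goes back to Born and Huang \cite{BH}, first eliminates the electrons and then passes to long waves. We justify the outcome of both steps directly from the Schr\"odinger equation, for nonlinear waves and for crystals of arbitrary size.

\subsection{The mathematical setting}
The cells of the crystal are indexed by the discrete torus $\Lambda_L=(\Z/L\Z)^\nu$, and $N=L^\nu$. Cell $j$ carries heavy variables
\[
y_j=(y_j^\ac,y_j^\op)\in\R^m\times\R^{m'},\qquad m\ge1,\quad m'\ge0.
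\]
The acoustic part $y_j^\ac$ is the displacement of the cell. The optical part $y_j^\op$, which may be absent, describes the relative positions of its atoms. With $\hat1,\dots,\hat\nu$ the unit vectors of $\Z^\nu$, the strain is
\[
(Dy)_j=\Big(\big(y^\ac_{j+\hat\alpha}-y^\ac_j\big)_{1\le\alpha\le\nu},\ y_j^\op\Big)\in\M:=\R^{m\times\nu}\times\R^{m'}.
\]
Each cell also carries light degrees of freedom, either continuous variables $x_j$ or lattice fermions. The wave function solves
\begin{equation}\label{eq:schrod}
i\eps\d_t\psi=H^\eps\psi,\qquad H^\eps=H_x+H_y^\eps+W(y),
\end{equation}
where $\eps^2\in(0,1]$ is the mass ratio and
\[
H_x=\sum_jh_j,\qquad H_y^\eps=-\frac{\eps^2}2\Delta_y+\sum_jV\big((Dy)_j\big),\qquad W(y)=\sum_jW_j(Dy).
\]
The operator $W_j$ acts on the light variables near $j$ and depends on the strains near~$j$. It is not assumed to be small or slowly varying. In these units, the light variables, the lattice vibrations and the macroscopic waves evolve on the time scales $\eps$, $1$ and~$L$.

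\subsection{Relation with previous work}
Our starting point is the work of Burghardt, Carles, Fermanian Kammerer, Lasorne and Lasser \cite{BCFLL}. For Hamiltonians of the form $H_x+H_y^\eps+W$, they construct quantum-classical approximations of product form, with an error in norm bounded by
\[
K_0\Big(\sqrt\eps+\frac{\|\nabla_yW\|_{L^\infty}}{\sqrt\eps}\Big)e^{K_1t}.
\]
This requires a very flat coupling and times $O(\log(1/\eps))$, and the constants depend on the dimension. Given a spectral gap, time-dependent Born--Oppenheimer theory dispenses with flatness, for a fixed number of particles \cite{Hag,ST}. The same is true of the analysis of mean-field quantum-classical dynamics in \cite{BNS}. For equilibrium observables, an estimate that is uniform in the number of particles is obtained in \cite{Bayer} under an ergodic hypothesis. The many-body adiabatic theorems of \cite{BDF,HT} are uniform in the volume, but there the slow variables are prescribed parameters.

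On the classical side, elastodynamics has been derived from Newton's equations in \cite{EM,OT,Braun}, for motions whose strain is close to a smooth profile at every site. The passage from effective one-electron models to elasticity has been studied in the static case, see \cite{ELu}. A combination of these two groups of results could only concern an iterated limit, where $\eps\to0$ is taken first. In a real crystal, $L$ is much larger than $1/\eps$. The total energy of the quantum fluctuations is of order $\eps N\gg1$, and no uniform control of the strains is available. Known derivations of Euler equations in such a r\'egime add noise to the dynamics \cite{OVY} or assume ergodicity \cite{NY}. We are not aware of an earlier derivation of nonlinear elastodynamics from a Schr\"odinger equation.

Several of our tools are borrowed. The relative energy method is due to Dafermos \cite{Daf}. Its combination with a nonlinear G\aa rding inequality for quasiconvex energies is due to Koumatos and Spirito \cite{KS}. The quasi-local inverse of the Liouvillian comes from \cite{HW,BMNS}. Relative form bounds for perturbations that annihilate the ground state were developed in \cite{BrH,MZ} in order to prove the stability of spectral gaps. Our main observation is that such a bound can take the place of the ergodic hypothesis.

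\subsection{Homogeneously strained crystals.}
We first clamp the heavy variables at a constant strain $F\in\M$. Let $\Phi(F)$ be the resulting ground state energy per cell, and $K\ge0$ the excitation energy of the light system. In a state with excitation energy $\delta$ per cell, the stress generally deviates from $\Phi'(F)$ by $\sqrt\delta$. This is too much for a Gronwall argument. Proposition~\ref{prop:key} shows that, for \emph{every} strain field $F+\rho$,
\[
\sum_j\big(\text{stress}_j-\Phi'(F)-\Phi''(F)\rho_j\big)=\text{commutator}+O\big(K+|\rho|^2\big)
\]
in the sense of operators, up to finite size corrections. The commutator is a time derivative and averages out. No gap is needed at the strain $F+\rho$, so that large fluctuations of the heavy variables do no harm.

\subsection{Dimension reduction on the macroscopic time scale.}
In the second part of the paper, we take a smooth solution $U$ of
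\[
\d_\tau^2U=\dive\Phi'(\nabla U),
\]
written here for $m'=0$. For product initial data matching $U$, we prove that
\[
\frac1N\sum_j\Big\<\psi(t),\Big(\big|{-i\eps\nabla_{y_j}}-\d_\tau U(\tfrac tL,\tfrac jL)\big|^2+\big|(Dy)_j-\nabla U(\tfrac tL,\tfrac jL)\big|^2\Big)\psi(t)\Big\>\le C\big(\eps+L^{-\theta}\big)
\]
for $0\le t\le LT$, where $C$ depends neither on $\eps$ nor on $L$. This follows from Theorem~\ref{thm:main}, which allows arbitrary initial data and also covers variational approximations of \eqref{eq:schrod}. Proposition~\ref{prop:obs} shows that the light system is locally in the ground state for the local strain. It also improves the error on macroscopic expectation values from $\sqrt\eps$ to $\eps$.

\section{Assumptions}\label{sec:hyp}
We formulate the assumptions on all rectangular tori $\Lambda=\prod_\alpha\Z/\ell_\alpha\Z$ whose sides are at least some fixed $\ell_0$. We write $|j-k|$ for the maximum distance on $\Lambda$, and $B(j,n)$ for the balls. For vectors indexed by $\Lambda$, $|\cdot|$ is the Euclidean norm, without normalization. Constants $C,c>0$ never depend on the torus, on $\eps$, on the strain field or on the quantum state. Operator inequalities are meant in the form sense.

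\subsection{Assumptions on locality and growth}
The Hilbert space $\mathfrak H_\Lambda$ of the light system and its local algebras $\A_Z$, $Z\subset\Lambda$, are of one of two types.
\begin{itemize}
\item $\mathfrak H_\Lambda=\bigotimes_{j\in\Lambda}\mathfrak h$ with $\mathfrak h$ separable, and $\A_Z$ consists of the bounded operators acting on the factors in $Z$. The $h_j$ are copies of a self-adjoint operator $h$ on $\mathfrak h$ that is bounded below.
\item $\mathfrak H_\Lambda$ is the fermionic Fock space over $\ell^2(\Lambda;\C^{n_0})$, and $\A_Z$ consists of the even polynomials in the creation and annihilation operators of $Z$. Here $h_j=0$.
\end{itemize}
In both cases, the algebras of disjoint sets act on separate tensor factors.

\begin{hyp}\label{hyp:pot}
The function $V\in C^\infty(\M;\R)$ has bounded derivatives of every order $\ge2$. For $r\in\M^\Lambda$, the operator $W_j(r)\in\A_{B(j,R)}$ is self-adjoint and depends only on $(r_k)_{k\in B(j,R)}$. The $W_j$ are the translates of a single function $W_0$, independent of $\Lambda$, which is smooth in operator norm and bounded together with its derivatives. Moreover, $\ell_0\ge2R+2$.
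\end{hyp}

Bounded interatomic potentials of finite range can be included in $W_j$. We set
\[
H_\Lambda(r)=\sum_{j\in\Lambda}\big(h_j+V(r_j)+W_j(r)\big),\qquad E_\Lambda(r)=\inf\spec H_\Lambda(r),
\]
so that $H^\eps=-\frac{\eps^2}2\Delta_y+H_{\Lambda_L}(Dy)$. We identify $F\in\M$ with a constant strain field, and write $\Phi_\Lambda(F)=E_\Lambda(F)/|\Lambda|$.

To measure how well $A\in\A_\Lambda$ is localized near $j$, we use
\[
\|A\|_{j,\kappa}=\|A\|+\sup_{n\ge0}\,(1+n)^\kappa\dist(A,\A_{B(j,n)}).
\]
A family $(A_j)_{j\in\Lambda}$ is \emph{quasi-local} if $\|A_j\|_{j,\kappa}\le C_\kappa$ for every $\kappa$, uniformly in $j$, in the torus and in any parameters.

\subsection{Stable insulators}
Let $H=\sum_j(h_j+W_j)+{\rm const}$, with uniformly bounded self-adjoint $W_j\in\A_{B(j,R)}$, and let $K=H-\inf\spec H$. We say that $H$ has a \emph{stable ground state}, with constants $g,\gamma,\kappa>0$, if $\ker K$ is spanned by a unit vector $\Omega$, if $K\ge g$ on $\Omega^\perp$, and if
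\begin{equation}\label{eq:stable}
\sum_jA_j\le\gamma K\quad\text{whenever}\quad A_j=A_j^*,\quad A_j\Omega=0,\quad\|A_j\|_{j,\kappa}\le1\quad\text{for all }j.
\end{equation}
We write $\omega(A)=\<\Omega,A\Omega\>$.

\begin{hyp}\label{hyp:stab}
There is a bounded open set $\OO\subset\M$ such that the following holds for all $F\in\OO$ and all tori $\Lambda$, with uniform constants.
\begin{itemize}
\item[(S)] Spectral stability: $H_\Lambda(F)$ has a stable ground state.
\item[(M)] Mechanical stability: for some $c_0>0$ and all $X\in(\R^{m+m'})^\Lambda$,
\[
E_\Lambda(F+DX)-E_\Lambda(F)-\Phi_\Lambda'(F)\cdot\sum_j(DX)_j\ge c_0|DX|^2.
\]
\end{itemize}
\end{hyp}

For $m'=0$, the linear term in (M) vanishes. Then (M) says that the homogeneous configuration is the nondegenerate minimizer at given mean strain. This is the Cauchy--Born rule, see \cite{FT,CDKM}, and it does not require convexity.

The next result shows that (S) holds whenever the gap survives small perturbations, and provides explicit models. It is proved in Appendix~\ref{sec:proof-stable}.

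\begin{proposition}\label{prop:stable}
In each of the following cases, $H$ has a stable ground state, with constants independent of the torus.
\begin{enumerate}
\item $H$ has a simple ground state and a gap $g$, and the bottom of the spectrum of $H+\sum_jA_j$ is a simple isolated eigenvalue for all self-adjoint $A_j$ with $\|A_j\|_{j,\kappa}\le1/\gamma$.
\item $H$ is a sum of one-site operators, each with a simple ground state and a gap~$g$.
\item $H$ is the fermionic second quantization of a uniformly bounded finite range matrix $\mathsf t$ with no spectrum in $(-g,g)$.
\item $H=H_0+s\sum_jW_j'$, where $H_0$ has a stable ground state, $W'_j\in\A_{B(j,R)}$ is self-adjoint with $\|W_j'\|\le1$, and $|s|\le s_0$. Here $s_0>0$ does not depend on the torus.
\end{enumerate}
\end{proposition}

The existence of a gap in these models is known \cite{BrH,MZ,Has,DS}. We adapt arguments from these papers to obtain the inequality \eqref{eq:stable} itself.

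\begin{remark}\label{rem:open}
Assumption~\ref{hyp:stab} is an open condition. If (S) and (M) hold at a single strain $F_0$, then (S) holds near $F_0$ by Proposition~\ref{prop:stable}(4), and (M) holds near $F_0$ by \eqref{eq:Theta} below. For waves of small but fixed amplitude, it is thus enough to examine the crystal at rest.
\end{remark}

\subsection{Oscillator lattices and band insulators}

\begin{example}\label{ex:osc}
Let $\mathfrak h=L^2(\R^{n_0})$ and $h=-\frac12\Delta+V_1$, with $V_1$ smooth, at most quadratic and confining. Let $W_j$ be the multiplication by a smooth function of $x_j$ and of the neighbouring strains, bounded together with its derivatives. This Hamiltonian belongs to the class of \cite{BCFLL}, with $n_0N$ light variables. The operator $h+W_0(F)$ has compact resolvent and a simple ground state, and its gap is continuous in $F$. Hence (S) holds on every bounded set, whatever the size of the coupling. By Proposition~\ref{prop:stable}(4), weak bounded interactions between neighbouring $x_j$ may be added.
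\end{example}

\begin{example}\label{ex:band}
Let $\sum_jW_j(r)$ be a tight-binding Hamiltonian whose hopping amplitudes depend on the strain. If the Bloch matrices $\mathsf t(k,F)$ are invertible for $F\in\overline\OO$, then (S) holds, and the limit of $\Phi_\Lambda$ is
\[
\Phi(F)=V(F)+\int_{[0,2\pi]^\nu}{\rm tr}\min\big(\mathsf t(k,F),0\big)\frac{dk}{(2\pi)^\nu}.
\]
Condition (S) persists under a weak Hubbard interaction, or any other weak interaction of finite range between the electrons.
\end{example}

\begin{example}\label{ex:mech}
Take a light system satisfying (S), and add a scalar potential $\lambda\mathcal V(y)$ of the form allowed by Assumption~\ref{hyp:pot}. By \eqref{eq:Theta}, the light system contributes at least $-C|DX|^2$ to the left hand side of (M). So (M) holds for large $\lambda$ if it holds for $\mathcal V$ alone, for instance if $\mathcal V$ is uniformly convex in the strain.

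Rotation invariant potentials are also allowed. Let $m=\nu\ge2$ and $m'=0$, and interpolate $y$ affinely on the standard triangulation of the lattice. Suppose that
\[
\mathcal V(0)=0,\qquad\mathcal V(y)\ge c\int\dist^2\big({\rm Id}+\nabla y,SO(\nu)\big).
\]
This can be arranged with a bounded rotation invariant energy on each simplex, and a function $V$ of $|{\rm Id}+r_j|$ that supplies the growth at infinity. By the rigidity theorem of \cite{FJM}, applied on a cube made of whole periods, the integral is at least $c\int|{\rm Id}+\nabla y-\mathsf R|^2$ for some rotation $\mathsf R$. Since $\nabla y$ has mean zero, we get $\mathcal V(y)\ge c|Dy|^2$. Thus (M) holds at $F=0$, and nearby by Remark~\ref{rem:open}.
\end{example}

\section{Homogeneously strained crystals}\label{sec:hom}
In this section the heavy variables are clamped. We suppose that Assumption~\ref{hyp:pot} and condition (S) hold, and we denote by $\omega_{\Lambda,F}$ the ground state of $H_\Lambda(F)$.

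\subsection{The stored energy}
We first identify the coefficients of the limit equation. A \emph{local observable} is a fixed self-adjoint $A\in\A_{B(0,n)}$, regarded as an operator on every sufficiently large torus. Its translate to the cell $j$ is written $A_j$. The following statement is proved in Appendix~\ref{sec:proof-limit}.

\begin{proposition}\label{prop:limit}
Let $\ell$ denote the shortest side of $\Lambda$.
\begin{enumerate}
\item There is $\Phi\in C^\infty(\OO)$ such that $\|\Phi_\Lambda-\Phi\|_{C^2(\mathcal C)}\le C\ell^{-\beta}$ for every compact $\mathcal C\subset\OO$ and every $\beta<1$.
\item For every local observable $A$, there is a locally Lipschitz function $F\mapsto\omega_F(A)$ on $\OO$ such that $|\omega_{\Lambda,F}(A)-\omega_F(A)|^2\le C/\ell$.
\item If {\rm(M)} holds, then $M\cdot\Phi''(F)M\ge2c_0|M|^2$ for all $M=(a\otimes k,b)$ with $a\in\R^m$, $k\in\R^\nu$, $b\in\R^{m'}$.
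\end{enumerate}
\end{proposition}

\subsection{Estimates for energy and stress}
For $F\in\OO$ and any $\rho\in\M^\Lambda$, let
\begin{align*}
K_\Lambda(F,\rho)&=H_\Lambda(F+\rho)-\sum_j\big(\Phi_\Lambda(F)+\Phi'_\Lambda(F)\cdot\rho_j\big),\\
\Theta_\Lambda(F,\rho)&=\inf\spec K_\Lambda(F,\rho).
\end{align*}
Thus $K_\Lambda(F):=K_\Lambda(F,0)$ is the excitation energy, and (M) reads $\Theta_\Lambda(F,DX)\ge c_0|DX|^2$. We write $\d_M$ for the derivative with respect to $F$ in the direction $M\in\M$. Then
\begin{equation}\label{eq:dM}
\d_MK_\Lambda(F,\rho)=\sum_jM\cdot\big(\d_{r_j}H_\Lambda(F+\rho)-\Phi_\Lambda'(F)-\Phi_\Lambda''(F)\rho_j\big)
\end{equation}
compares the microscopic stress with the linearized constitutive law.

\begin{proposition}\label{prop:key}
There are self-adjoint operators $G_\Lambda(F,M)=\sum_jG_j(F,M)$, linear in $M$ and preserving the domain of $H_x$, with the following properties. For $|M|\le1$, the family $(G_j)$ and all its derivatives in $F$ are quasi-local. For all $F\in\OO$ and all $\rho\in\M^\Lambda$,
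\begin{gather}
\tfrac12K_\Lambda(F)-C|\rho|^2\le K_\Lambda(F,\rho)\le\tfrac32K_\Lambda(F)+C|\rho|^2,\label{eq:energy}\\
\pm\big(\d_MK_\Lambda(F,\rho)+i[G_\Lambda(F,M),K_\Lambda(F,\rho)]\big)\le C|M|\big(K_\Lambda(F)+|\rho|^2\big).\label{eq:stress}
\end{gather}
Moreover, if the segment $[F,F']$ is contained in $\OO$, then
\begin{equation}\label{eq:Theta}
|\Theta_\Lambda(F,\rho)|\le C|\rho|^2,\qquad|\Theta_\Lambda(F,\rho)-\Theta_\Lambda(F',\rho)|\le C|F-F'|\,|\rho|^2.
\end{equation}
\end{proposition}

\begin{remark}
In an eigenstate of $K_\Lambda(F)$, the commutator has expectation zero. For $\rho=0$, the estimate \eqref{eq:stress} therefore bounds the logarithmic derivative of every many-body excitation energy with respect to the strain. In the language of solid state physics, the Gr\"uneisen parameters of the light system are bounded uniformly in the volume.
\end{remark}

\section{An exemplary proof}\label{sec:exproof}
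We prove Proposition~\ref{prop:key} here, since it contains the quantum part of the argument. We need two lemmas, whose proofs are in Appendix~\ref{sec:general}. The first one collects the standard properties of the construction of \cite{HW,BMNS}.

\begin{lemma}\label{lem:filter}
Let $H=\sum_j(h_j+W_j)+{\rm const}$ have a simple ground state and a gap~$g$. There are linear maps $A\mapsto\overline A$ and $A\mapsto\I(A)$ on $\A_\Lambda$, preserving self-adjointness and quasi-locality, such that $\I(A)$ preserves the domain of $H_x$ and
\begin{equation}\label{eq:filter}
A=\overline A+i[K,\I(A)],\qquad\overline A\,\Omega=\omega(A)\Omega.
\end{equation}
Suppose that the $W_j$ depend smoothly on finitely many parameters, with uniformly bounded derivatives and a uniform gap. Let $\d$ be a directional derivative, and $G=\sum_j\I(\d W_j)$. Then all derivatives of the family $(\I(\d W_j))$ are quasi-local, and
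\begin{gather}
\d K+i[G,K]=\sum_j\big(\overline{\d W_j}-\omega(\d W_j)\big),\label{eq:dK}\\
\d\big(\omega(A)\big)=\omega\big(\d A+i[G,A]\big).\label{eq:domega}
\end{gather}
For a single parameter $s\in[0,s_*]$, $s_*\le1$, the unitary solution of $\d_s\U=-iG\U$, $\U_0=1$, preserves the domain of $H_x$ and maps the ground state at $0$ to a ground state at~$s$. It satisfies $\|\U_s^*A\U_s\|_{j,\kappa}\le C_\kappa\|A\|_{j,\kappa}$.
\end{lemma}

The second lemma says that a stable ground state has a bounded static susceptibility.

\begin{lemma}\label{lem:susc}
Let $H$ have a stable ground state, and let $(A_j)$ be a self-adjoint quasi-local family with $\omega(A_j)=0$. Then, for all $a\in\R^\Lambda$ and $\lambda>0$,
\begin{equation}\label{eq:susc}
\pm\sum_ja_jA_j\le\lambda K+\frac C\lambda|a|^2.
\end{equation}
Consequently, $\sum_j\<A_j\>^2\le C\<K\>$ in every state.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
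We drop the index $\Lambda$, and take
\[
G=G(F,M)=\sum_j\I\big(\d_MW_j(F)\big).
\]
Let $A_k(F)=\d_{\rho_k}K(F,0)=\d_{r_k}H(F)-\Phi_\Lambda'(F)$. The components of $A_k$ form quasi-local families. The ground state is simple, hence translation invariant, so $\omega(\d_{r_k}H(F))$ does not depend on $k$. By the Hellmann--Feynman formula, its sum over $k$ is $|\Lambda|\Phi_\Lambda'(F)$. Therefore
\begin{equation}\label{eq:meanzero}
\omega_{\Lambda,F}\big(A_k(F)\big)=0\qquad\text{for all }F\in\OO.
\end{equation}

\noindent$\bullet$ The second derivatives $\d_{r_k}\d_{r_l}H(r)$ are uniformly bounded, and vanish for $|k-l|>2R$. Taylor's formula gives
\[
\Big\|K(F,\rho)-K(F)-\sum_k\rho_k\cdot A_k\Big\|\le C|\rho|^2.
\]
Now \eqref{eq:energy} follows from \eqref{eq:meanzero} and Lemma~\ref{lem:susc}, applied to each component.

\smallskip\noindent$\bullet$ For \eqref{eq:stress}, we may assume $|M|=1$. Consider the bounded operator
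\[
B(\rho)=\d_MK(F,\rho)+i[G,K(F,\rho)].
\]
By \eqref{eq:dK} and \eqref{eq:filter}, $B(0)$ is the sum of a self-adjoint quasi-local family whose members annihilate $\Omega$. Hence \eqref{eq:stable} yields $\pm B(0)\le CK(F)$.

Next, $\d_{\rho_k}B(0)=\d_MA_k+i[G,A_k]$ is quasi-local by Lemma~\ref{lem:local}(1). By \eqref{eq:domega} and \eqref{eq:meanzero},
\[
\omega\big(\d_{\rho_k}B(0)\big)=\d_M\big(\omega(A_k)\big)=0.
\]
Lemma~\ref{lem:susc} then gives $\pm\sum_k\rho_k\cdot\d_{\rho_k}B(0)\le K(F)+C|\rho|^2$.

Finally,
\[
\d_{\rho_k}\d_{\rho_l}B(\rho)=\d_M\d_{r_k}\d_{r_l}H(F+\rho)+i\big[G,\d_{r_k}\d_{r_l}H(F+\rho)\big].
\]
This vanishes for $|k-l|>2R$. It is bounded uniformly in $\rho$, by Assumption~\ref{hyp:pot} and Lemma~\ref{lem:local}(1). The second order Taylor remainder of $B$ thus has norm at most $C|\rho|^2$, and \eqref{eq:stress} follows.

\smallskip\noindent$\bullet$ The first bound in \eqref{eq:Theta} follows from \eqref{eq:energy}. For the second, let $M=F'-F$ and $F_s=F+sM$, and let $\U_s$ be as in Lemma~\ref{lem:filter}. By \eqref{eq:energy}, for $C_1$ large,
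\[
T_s:=\U_s^*\big(K(F_s,\rho)+C_1|\rho|^2\big)\U_s\ge\tfrac12\,\U_s^*\big(K(F_s)+|\rho|^2\big)\U_s.
\]
Hence \eqref{eq:stress} gives $\pm\d_sT_s\le C|M|T_s$, and so $e^{-C|M|}T_0\le T_1\le e^{C|M|}T_0$. The bottom of the spectrum of $T_s$ is $\Theta(F_s,\rho)+C_1|\rho|^2$, which lies in $[0,C|\rho|^2]$. Since $\OO$ is bounded, the claim follows.
\end{proof}

\section{Dimension reduction on the macroscopic time scale}\label{sec:macro}
We return to the dynamics on $\Lambda_L$, under Assumptions~\ref{hyp:pot} and~\ref{hyp:stab}.

\subsection{Macroscopic scaling}
The macroscopic variables are $\tau=t/L$ and $\xi=j/L\in\T^\nu=(\R/\Z)^\nu$. The equations of elastodynamics for $U=(U^\ac,U^\op)$ are
\begin{equation}\label{eq:elast}
\d_\tau^2U^\ac=\dive\,\Phi'(\mathbf F)^\ac,\qquad\Phi'(\mathbf F)^\op=0,\qquad\mathbf F=(\nabla U^\ac,U^\op),
\end{equation}
where the superscripts refer to the two factors of $\M$. The second equation says that the atoms inside a cell are in equilibrium. By Proposition~\ref{prop:limit}(3), it can be solved for $U^\op$ near any of its solutions, and the remaining system satisfies the Legendre--Hadamard condition. Local existence of smooth solutions for such systems is classical \cite{HKM}.

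We fix a solution $U\in C^\infty([0,T]\times\T^\nu)$ such that $\mathbf F$ takes its values in $\OO$, and set
\[
q_j(t)=(LU^\ac,U^\op)(t/L,j/L),\qquad p(t)=\dot q(t),\qquad F_j(t)=\mathbf F(t/L,j/L).
\]
With $P=-i\eps\nabla_y$, the deviations from this motion are described by
\[
X=y-q(t),\qquad\Xi=P-p(t),\qquad K(t)=H_{\Lambda_L}(Dq(t))-E_{\Lambda_L}(Dq(t))\ge0.
\]
Writing $\<B\>=\<\psi(t),B\psi(t)\>$, we measure the error by
\begin{equation}\label{eq:error}
\E(t)=\frac1N\big\<\,|\Xi|^2+|DX|^2+L^{-2}|X|^2+K(t)\,\big\>.
\end{equation}
The first three terms are the mean square errors in velocity, strain and macroscopic displacement. The last one is the excitation energy of the light system per cell.

\subsection{Exact and mean-field dynamics}
Let $L^2=L^2(\R^{(m+m')N};\mathfrak H_{\Lambda_L})$. Let $\Sigma^2$ be the space of $\psi\in L^2$ with $|y|^2\psi,\Delta_y\psi\in L^2$, and let $\mathcal D=\{\psi\in\Sigma^2:H_x\psi\in L^2\}$. We call a normalized function
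\[
\psi\in C([0,t_*];\mathcal D)\cap C^1([0,t_*];L^2),\qquad t_*\le LT,
\]
an \emph{admissible evolution} if the residual $i\eps\d_t\psi-H^\eps\psi$ is orthogonal to $\d_t\psi$ and to $B\psi$, whenever $B\in\A_{\Lambda_L}$, $B=|y|^2$, or $B$ is a component of $y$ or $P$.

\begin{example}\label{ex:exact}
The solution of \eqref{eq:schrod} with normalized data in $\mathcal D$ is admissible on $[0,LT]$. Indeed, $H_y^\eps$ has an at most quadratic potential, so its group is strongly continuous on $\Sigma^2$, see e.g.\ \cite{Carles}. The same holds for $H_x$, which commutes with $H_y^\eps$, and $W$ is bounded on $\Sigma^2$. The solution is thus continuous both in $\Sigma^2$ and in the domain of $H^\eps$, hence in $\mathcal D$.
\end{example}

\begin{example}\label{ex:hartree}
The mean-field approximation of \cite{BCFLL} is $\psi=e^{\frac i\eps\int_0^t\<W\>}\phi^x\otimes\phi^y$, where
\[
i\eps\d_t\phi^x=(H_x+\<W\>_y)\phi^x,\qquad i\eps\d_t\phi^y=(H_y^\eps+\<W\>_x)\phi^y,
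\]
and $\<W\>_x$, $\<W\>_y$ are the partial averages. Since $W$ is bounded together with its derivatives, the solution is global and $\phi^y$ stays in $\Sigma^2$. Then $\<W\>_y$ is $C^1$ in time, so that $\phi^x$ stays in the domain of $H_x$. The residual is $-(W-\<W\>_x-\<W\>_y+\<W\>)\psi$. It is orthogonal to all vectors $\varphi\otimes\phi^y$ and $\phi^x\otimes\varphi$, so $\psi$ is admissible.
\end{example}

\begin{example}\label{ex:mc}
For the multi-configuration ansatz $\psi=\sum_{l\le J}\phi_l^x\otimes\phi_l^y$, the Dirac--Frenkel principle \cite{Lubich} makes the residual orthogonal to the tangent space of the manifold of functions of rank $J$. This space contains $\d_t\psi$, and it contains $B\psi$ whenever $B$ acts on one factor only. The approximation is therefore admissible for every $J$, as long as it exists with the above regularity.
\end{example}

\subsection{The approximation results}
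Our main result is the following stability estimate. Its proof is given in Appendix~\ref{sec:proof-macro}.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{hyp:pot} and~\ref{hyp:stab} hold. Let $U$ be a smooth solution of \eqref{eq:elast} on $[0,T]\times\T^\nu$ with $\mathbf F\in\OO$, and let $0<\theta<1/2$. There exist $C$ and $L_0$ such that, for all $L\ge L_0$, all $\eps\in(0,1]$ and every admissible evolution on $[0,t_*]\subset[0,LT]$,
\[
\sup_{0\le t\le t_*}\E(t)\le C\big(\E(0)+L^{-\theta}\big).
\]
\end{theorem}

Consider in particular product data
\begin{equation}\label{eq:data}
\psi(0)=\varphi_0\otimes(\pi\eps)^{-d/4}\exp\Big(-\frac{|y-q(0)|^2}{2\eps}+\frac i\eps\,p(0)\cdot(y-q(0))\Big),
\end{equation}
where $d=(m+m')N$. Here $\varphi_0$ is a ground state of $K(0)$, or any unit vector in its domain with $\<\varphi_0,K(0)\varphi_0\>\le\eps N$. At time zero, $\<|X|^2\>=\<|\Xi|^2\>=\eps d/2$, so that $\E(0)\le C\eps$.

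\begin{corollary}\label{cor:product}
For the data \eqref{eq:data} and $L\ge L_0$, both the solution of \eqref{eq:schrod} and its mean-field approximation satisfy
\[
\sup_{0\le t\le LT}\E(t)\le C\big(\eps+L^{-\theta}\big).
\]
\end{corollary}

\begin{remark}
The order $\eps$ is optimal. Each acoustic component of $\Xi_j$ has a commutator of modulus $\eps$ with a component of $(DX)_j$. The uncertainty principle thus gives $\E\ge\eps$ in every state. We do not claim that the exponent $\theta$ is optimal.
\end{remark}

\begin{remark}
The limits $L\to\infty$ and $\eps\to0$ can be taken in either order, or together at any relative speed. The times covered by the theorem may thus exceed any prescribed function of $\eps$. The data may be entangled, and by linearity they may be mixed. They may also contain large strains and velocities in a small fraction of the cells.
\end{remark}

We turn to observables. Theorem~\ref{thm:main} and the Cauchy--Schwarz inequality would give an error $\sqrt\eps$ on the mean velocity and displacement. As in \cite{BCFLL}, one can do better. The next result is proved in Appendix~\ref{sec:proof-obs}.

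\begin{proposition}\label{prop:obs}
In the setting of Theorem~\ref{thm:main}, the following estimates hold for $0\le t\le t_*$.

\smallskip\noindent
Light variables: for every local observable $A$,
\[
\frac1N\sum_j\big|\<A_j\>-\omega_{F_j(t)}(A)\big|^2\le C_A\big(\E(0)+L^{-\theta}\big).
\]

\noindent
Heavy variables: if $\<X\>=\<\Xi\>=0$ at time zero, then for every $\varphi\in C^\infty(\T^\nu;\R^m)$,
\[
\Big|\frac1N\sum_j\varphi(\tfrac jL)\cdot\<\Xi_j^\ac\>\Big|+\Big|\frac1N\sum_j\varphi(\tfrac jL)\cdot\frac{\<X^\ac_j\>}L\Big|\le C_\varphi\big(\E(0)+L^{-\theta}\big).
\]
\end{proposition}

In particular, for the data \eqref{eq:data}, the mean-field approximation reproduces the macroscopic velocity and displacement of the exact solution up to $O(\eps+L^{-\theta})$. This holds for a coupling of order one, in arbitrarily high dimension, and for times of order $L$.

\section{Conclusion and outlook}
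We have reduced the Schr\"odinger equation of an insulating crystal to a nonlinear wave equation in $\nu$ space dimensions. The error bounds are uniform in the size of the crystal and hold on the macroscopic time scale (Theorem~\ref{thm:main}, Proposition~\ref{prop:obs}). The proof uses the dynamics only through energy conservation and a few Ehrenfest identities, which is why it also applies to tensorized approximations.

Several questions are left open. At fixed $\eps$, an error $O(\eps)$ remains as $L\to\infty$. Removing it would require including the zero-point motion in the stored energy, and hence an analogue of \eqref{eq:stress} for gapless phonons. Condition (M) is global, so it excludes crystals that are only metastable. Our estimates are averages over the cells, and they stop when shocks form. Finally, neither metals nor unscreened Coulomb forces are covered.

\appendix

\section{General estimation lemmas}\label{sec:general}
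We use the Lieb--Robinson bound in the following form, see \cite[Section~3]{NSY19} for tensor products and \cite[Sections~3--4]{NSY18} for fermions. Let $f(n)=e^{-an}(1+n)^{-b}$ with $a\ge0$ and $b>\nu$. Let $\Psi(Z,s)\in\A_Z$ be self-adjoint and continuous in $s$, with
\[
\sum_{Z\ni k,l}\|\Psi(Z,s)\|\le J_0f(|k-l|)\qquad\text{for all }k,l.
\]
Let $\U_s$ be the propagator generated by $\sum_Z\Psi(Z,s)$ plus arbitrary self-adjoint one-site operators. Then, for $A\in\A_Z$ and $Z\subset Y$,
\begin{equation}\label{eq:LR}
\dist(\U_s^*A\U_s,\A_Y)\le C\|A\|\,e^{CJ_0|s|}\sum_{k\in Z}\sum_{l\notin Y}f(|k-l|).
\end{equation}

\begin{lemma}\label{lem:local}
Let $(A_j)$ and $(B_j)$ be quasi-local.
\begin{enumerate}
\item We have $\|[A_j,B_k]\|\le C_\kappa(1+|j-k|)^{-\kappa}$, and the families $(A_jB_j)$ and $([\sum_kB_k,A_j])_j$ are quasi-local. If $B\in\A_Z$, then $\|[\sum_jA_j,B]\|\le C|Z|\,\|B\|$.
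\item For $H$ as in Lemma~\ref{lem:filter} and $\alpha_s(A)=e^{isH}Ae^{-isH}$, we have
\[
\|\alpha_s(A)\|_{j,\kappa}\le C_\kappa(1+|s|)^\kappa\|A\|_{j,\kappa}.
\]
\item If $B_j=B_j(s)$ is self-adjoint and norm continuous, and $\U_s$ is the propagator generated by $\sum_jB_j(s)$, then $\|\U_s^*A\U_s\|_{j,\kappa}\le C_\kappa\|A\|_{j,\kappa}$ for $0\le s\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the first bound, approximate $A_j$ and $B_k$ on disjoint balls. For the last one, approximate $A_j$ on the largest ball around $j$ that avoids $Z$, and sum over $j$. This argument also applies if $B$ acts on further sites outside the torus. The assertion on products is clear.

If $n\ge2|j-k|$, then $B(k,n/2)\subset B(j,n)$, so $[B_k,A_j]$ is within $C_\kappa(1+n)^{-\kappa}$ of $\A_{B(j,n)}$. Using the norm bound for smaller $n$, we obtain
\[
\dist([B_k,A_j],\A_{B(j,n)})\le C_\kappa(1+n+|j-k|)^{-\kappa}
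\]
for all $n$ and $\kappa$. It remains to sum over $k$.

(2) Approximate $A$ on $B(j,n/2)$, and apply \eqref{eq:LR} with $a=1$ and $Y=B(j,n)$. This gives
\[
\dist(\alpha_s(A),\A_{B(j,n)})\le C\|A\|_{j,\kappa}\big((1+n)^{-\kappa}+(1+n)^\nu e^{C|s|-n/2}\big).
\]
We use this for $n\ge4C|s|$, and the trivial bound $\|A\|$ otherwise.

(3) Let $b=\kappa+2\nu+1$. By telescoping, we write $B_j=\sum_nB_{j,n}$, where $B_{j,n}\in\A_{B(j,n)}$ is self-adjoint and $\|B_{j,n}\|\le C(1+n)^{-b-\nu-1}$. Continuity in $s$ is obtained by choosing the approximants on a fine grid and interpolating. A ball of radius $n$ can contain $k$ and $l$ only if $n\ge|k-l|/2$, and at most $C(1+n)^\nu$ such balls do. Hence \eqref{eq:LR} applies with $a=0$. We conclude as in (2), the double sum now being at most $C(1+n)^{2\nu-b}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Choose a real Schwartz function $w$ with $\int w=1$, whose Fourier transform is supported in $(-g,g)$. Define the strong integrals
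\[
\overline A=\int w(s)\alpha_s(A)\,ds,\qquad\I(A)=-\int w(s)\int_0^s\alpha_u(A)\,du\,ds.
\]
The spectral theorem gives $\overline A\Omega=\omega(A)\Omega$. The map $v\mapsto\alpha_v(\I(A))$ is strongly differentiable at $0$, with derivative $A-\overline A$. Hence $\I(A)$ preserves the domain of $H$, and \eqref{eq:filter} holds. The local algebras are weak-$*$ closed, so the norms $\|\cdot\|_{j,\kappa}$ can be taken inside these integrals. Quasi-locality then follows from Lemma~\ref{lem:local}(2).

For the derivatives, we iterate Duhamel's formula
\[
\d\big(\alpha_s(A)\big)=\alpha_s(\d A)+\int_0^s\alpha_u\Big(i\Big[\sum_k\d W_k,\alpha_{s-u}(A)\Big]\Big)du.
\]
By Lemma~\ref{lem:local}(1)--(2), every derivative of $\alpha_s(\d W_j)$ has norms $\|\cdot\|_{j,\kappa}$ that grow polynomially in $s$. These bounds can be integrated against $w$.

The Hellmann--Feynman formula gives $\d K=\sum_j(\d W_j-\omega(\d W_j))$, so \eqref{eq:dK} follows from \eqref{eq:filter}. Applying \eqref{eq:dK} to $\Omega$, we find $(\d K)\Omega=iKG\Omega$. Differentiating $K\Omega=0$ then gives $K(\d\Omega+iG\Omega)=0$. Thus $\d\Omega+iG\Omega$ is a multiple of $\Omega$, and the multiple is imaginary by normalization. This proves \eqref{eq:domega}.

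By \eqref{eq:filter}, $[H_x,G]$ is bounded and norm continuous in $s$. The equation for $\U_s$ can therefore be solved in the domain of $H_x$. By \eqref{eq:domega}, $\omega_s(\U_sA\U_s^*)$ is constant for every bounded $A$, so $\U_s$ transports the ground state. The last bound is Lemma~\ref{lem:local}(3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:susc}]
Let $J=\sum_ja_j\I(A_j)$ and $B=i[K,J]=\sum_ja_j(A_j-\overline{A_j})$. By Lemma~\ref{lem:local}(1) and the Schur test, $\|[J,B]\|\le C|a|^2$. Hence
\[
0\le e^{iJ}Ke^{-iJ}=K-\int_0^1e^{isJ}Be^{-isJ}ds\le K-B+C|a|^2.
\]
The family $(\overline{A_j}{}^2)$ is quasi-local and annihilates $\Omega$, so \eqref{eq:stable} gives $\sum_j\overline{A_j}{}^2\le CK$. By Young's inequality, $\sum_ja_j\overline{A_j}\le K+C|a|^2$. Adding the two bounds, we obtain $\sum_ja_jA_j\le2K+C|a|^2$. Replacing $a$ by $\pm2a/\lambda$ yields \eqref{eq:susc}. For the last assertion, take $\lambda=1$ and $a_j=\<A_j\>/(2C)$.
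\end{proof}

\section{Proofs for homogeneously strained crystals}

\subsection{Proof of Proposition~\ref{prop:stable}}\label{sec:proof-stable}

(1) Let $(A_j)$ be as in \eqref{eq:stable}. For $0\le s\le1/\gamma$, the operator $K-s\sum_jA_j$ annihilates $\Omega$. The set of $s$ for which it is nonnegative is closed and contains $0$. At a point of this set, $0$ is a simple isolated eigenvalue. For nearby $s$, the low part of the spectrum consists of one simple eigenvalue, which must be the eigenvalue $0$ of $\Omega$. So the set is also open, and it contains $1/\gamma$.

\smallskip
(2) We prove slightly more, following \cite{BrH,MZ}. Suppose that $\pi_k\in\A_{\{k\}}$ is a rank one projection at the site $k$, that $\pi_k\Omega=\Omega$, and that $K\ge g\sum_k(1-\pi_k)$. We show that \eqref{eq:stable} holds with $\kappa=\nu+3$.

Fix $j$. Set $\Pi_{-1}=1$, $\Pi_n=\prod_{k\in B(j,n)}\pi_k$ and $\Delta_n=\Pi_{n-1}-\Pi_n$. The $\Delta_n$ are mutually orthogonal projections with sum $1-|\Omega\>\<\Omega|$. For $A'\in\A_{B(j,n)}$, we have $\|A'\Pi_n\|=\|A'\Omega\|$. Since $A_j\Omega=0$, this gives
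\[
\|A_j\Pi_n\|\le2\dist(A_j,\A_{B(j,n)})\le2(1+n)^{-\kappa}.
\]
As $A_j$ is self-adjoint, $\|\Delta_nA_j\Delta_{n'}\|\le C(1+\max(n,n'))^{-\kappa}$. By the Schur test,
\[
A_j\le C\sum_n(1+n)^{1-\kappa}\Delta_n\le C\sum_n(1+n)^{1-\kappa}\sum_{k\in B(j,n)}(1-\pi_k).
\]
We sum over $j$ and use $\sum_n(1+n)^{1-\kappa+\nu}<\infty$.

\smallskip
(3) We use the doubling device of \cite{Has}. Add a second copy of the fermions, so that the one-particle Hamiltonian is $\mathsf t\otimes\sigma_z$, where $\sigma_x,\sigma_z$ are Pauli matrices. Let $K'$ and $\Omega'$ be the excitation energy and the ground state of the second copy. The projection $\mathsf p=\mathbf 1(\mathsf t<0)$ has an exponentially decaying kernel, by the Combes--Thomas estimate. The unitary
\[
u=\exp\big(\tfrac{i\pi}2\,\mathsf p\otimes(1-\sigma_x)\big)=(1-\mathsf p)\otimes1+\mathsf p\otimes\sigma_x
\]
satisfies $u^*(\mathsf t\otimes\sigma_z)u=|\mathsf t|\otimes\sigma_z$. Its second quantization $\U$ has a quasi-local generator.

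Let $\pi_k$ project on the state in which the first copy is empty at $k$ and the second copy is full. Since $|\mathsf t|\ge g$,
\[
\U^*(K+K')\U\ge g\sum_k(1-\pi_k),
\]
and $\U^*(\Omega\otimes\Omega')$ is the corresponding product state. By Lemma~\ref{lem:local}(3), the argument of (2) applies to $(\U^*A_j\U)$. It gives $\sum_jA_j\le C(K+K')$. We conclude by evaluating the second copy in $\Omega'$.

\smallskip
(4) We may assume $s\ge0$. Let $[0,s_*]\subset[0,1]$ be the largest interval on which $H_s=H_0+s\sum_jW'_j$ has a simple ground state and a gap at least $g/2$. On this interval, Lemma~\ref{lem:filter} gives
\[
\d_s(\U_s^*K_s\U_s)=\sum_j\U_s^*\big(\overline{W_j'}-\omega_s(W_j')\big)\U_s.
\]
The terms on the right are quasi-local and annihilate $\Omega_0$. By \eqref{eq:stable} for $H_0$, their sum is at least $-CK_0$. Hence
\[
\U_s^*K_s\U_s\ge\tfrac34K_0\qquad\text{for }s\le\min(s_*,s_0),\quad s_0:=\min\big(1,1/(4C)\big).
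\]
For these $s$ the gap is at least $3g/4$, so $s_*\ge s_0$ by continuity. Finally, let $A_j\Omega_s=0$, with $A_j$ self-adjoint and $\|A_j\|_{j,\kappa}\le1$. Then $\U_s^*A_j\U_s$ annihilates $\Omega_0$, and so
\[
\sum_j\U_s^*A_j\U_s\le CK_0\le\tfrac43C\,\U_s^*K_s\U_s.
\]
This is \eqref{eq:stable} for $H_s$.\qed

\subsection{Proof of Proposition~\ref{prop:limit}}\label{sec:proof-limit}
We start with an observation that will be used repeatedly. Let $\Lambda$ be partitioned into boxes $Q$ with sides at least $\ell\ge\ell_0$, and regard each box as a torus. For $r\in\M^\Lambda$, we write $H_Q(r)$ for $H_Q(r|_Q)$, and similarly for other quantities. The one-site terms cancel in the difference
\begin{equation}\label{eq:cut}
H_\Lambda(r)-\sum_QH_Q(r)=\sum_Q\sum_{j\in Q}\big(W_j^\Lambda(r)-W_j^Q(r)\big).
\end{equation}
Only the sites within distance $R$ of a face contribute, and there are at most $C|\Lambda|/\ell$ of them. Since the $H_Q$ act on separate factors, it follows that
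\begin{equation}\label{eq:additive}
\Big|E_\Lambda(r)-\sum_QE_Q(r)\Big|\le C|\Lambda|/\ell\qquad\text{for all }r\in\M^\Lambda.
\end{equation}

(1) Any two tori tile a common larger torus. If $\Lambda$ tiles $\Lambda'$, then $|\Phi_\Lambda-\Phi_{\Lambda'}|\le C/\ell$ by \eqref{eq:additive}. So $\Phi_\Lambda$ converges as $\ell\to\infty$, and its limit satisfies $|\Phi_\Lambda-\Phi|\le C/\ell$.

We have $\d_M\Phi_\Lambda=\d_MV+\omega_{\Lambda,F}(\d_MW_0)$. Consider the families all of whose derivatives in $F$ are quasi-local. By Lemmas~\ref{lem:filter} and~\ref{lem:local}(1), this class is preserved by the map $A_j\mapsto\d_MA_j+i[G,A_j]$. Repeated use of \eqref{eq:domega} thus bounds every derivative of $\Phi_\Lambda$ on $\OO$, uniformly in $\Lambda$. Hence $\Phi$ is smooth. The claim follows from the interpolation inequality
\[
\|f\|_{C^2(\mathcal C)}\le C\|f\|_{C^0(\OO)}^{1-2/n}\|f\|_{C^n(\OO)}^{2/n},
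\]
with $n$ large.

\smallskip
(2) Let copies $Q$ of $\Lambda$ tile $\Lambda'$. By \eqref{eq:cut} and \eqref{eq:additive},
\[
\sum_Q\omega_{\Lambda',F}\big(K_Q(F)\big)\le C|\Lambda'|/\ell.
\]
On each $Q$, apply Lemma~\ref{lem:susc} in the state $\omega_{\Lambda',F}$ to the translates of $A-\omega_{\Lambda,F}(A)$. For large $\ell$, at least half of the translates on $Q$ are also translates on $\Lambda'$. By translation invariance, $|\omega_{\Lambda',F}(A)-\omega_{\Lambda,F}(A)|^2\le C/\ell$. This gives the limit and the rate. The Lipschitz property follows from \eqref{eq:domega}.

\smallskip
(3) Let $Z=(Z^\ac,Z^\op)$ be smooth on $\T^\nu$, and $\mathbf M=(\nabla Z^\ac,Z^\op)$. Apply (M) on $\Lambda_L$ to $X_j=s(LZ^\ac,Z^\op)(j/L)$, with $s$ small. By \eqref{eq:additive} with boxes of side about $\sqrt L$, we find as $L\to\infty$
\[
\int_{\T^\nu}\big(\Phi(F+s\mathbf M)-\Phi(F)-s\Phi'(F)\cdot\mathbf M\big)\ge c_0s^2\int_{\T^\nu}|\mathbf M|^2.
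\]
Let $s\to0$, and choose $Z$ such that $\mathbf M=(a\otimes k,b)\cos(2\pi k\cdot\xi)$. This proves the claim for $k\in\Z^\nu$. The general case follows by rescaling $a$ and by density.\qed

\section{Proof of error estimates in the macroscopic r\'egime}\label{sec:proof-macro}
In this appendix, $\Lambda=\Lambda_L$ with $L$ large, and
\[
\ell=\lceil\sqrt L\,\rceil,\qquad\eta=L^{-\theta},\qquad\rho=DX.
\]
Constants may depend on $U$, $T$ and $\theta$. The adjoint of $D$ is
\[
(D^*r)_j=\Big(\sum_\alpha(r^\ac_{j-\hat\alpha,\alpha}-r^\ac_{j,\alpha}),\ r_j^\op\Big).
\]
Write $F=(F_j(t))_j$ and $\Phi'(F)=(\Phi'(F_j))_j$. Taylor's formula and \eqref{eq:elast} give, uniformly in $j$ and $t$,
\begin{equation}\label{eq:consist}
Dq=F+O(L^{-1}),\qquad Dp=\dot F+O(L^{-2}),\qquad\dot p+D^*\Phi'(F)=O(L^{-2}).
\end{equation}

For each $t$ and $y$, we define three operators on $\mathfrak H_\Lambda$. They are the stress, the stress defect and the relative potential energy:
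\begin{gather*}
\sigma_j=\d_{r_j}H_\Lambda(Dy),\qquad S_j=\sigma_j-\Phi'(F_j)-\Phi''(F_j)\rho_j,\\
\K=H_\Lambda(Dy)-\sum_j\big(\Phi(F_j)+\Phi'(F_j)\cdot\rho_j\big).
\end{gather*}
Note that $\|\sigma_j\|\le C(1+|\rho_j|)$.

Along an admissible evolution, $\frac d{dt}\<H^\eps\>=2\,{\rm Re}\<\d_t\psi,H^\eps\psi\>=0$. For the self-adjoint operators $B$ in the definition, $\eps\frac d{dt}\<B\>=2\,{\rm Im}\<B\psi,H^\eps\psi\>$, as for the exact solution. Therefore
\begin{equation}\label{eq:ehrenfest}
\tfrac d{dt}\<X\>=\<\Xi\>,\qquad\tfrac d{dt}\<P\>=-D^*\<\sigma\>,\qquad\tfrac d{dt}\<|X|^2\>=2\,{\rm Re}\<X\cdot\Xi\>.
\end{equation}
If $G(t)\in\A_\Lambda$ is self-adjoint, is $C^1$ in norm and preserves the domain of $H_x$, then also
\begin{equation}\label{eq:ehrenfestG}
\eps\tfrac d{dt}\<G\>=\<i[\K,G]\>+\eps\<\dot G\>.
\end{equation}

\subsection{Freezing the strain}
A \emph{fine partition} is a partition of $\Lambda$ into boxes $Q$ with sides between $\ell$ and $2\ell$. Let $\mathbf M\in C^1([0,T]\times\T^\nu;\M)$, and $M_j(t)=\mathbf M(t/L,j/L)$. We choose a site in each box $Q$, and denote by $F_Q$ and $M_Q$ the values of $F_j$ and $M_j$ there.

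\begin{lemma}\label{lem:freeze}
For every fine partition, and all $t$ and $y$,
\begin{gather}
\Big\|\K-\sum_QK_Q(F_Q,\rho)\Big\|\le C\eta(N+|\rho|^2),\label{eq:freezeK}\\
\Big\|\sum_jM_j\cdot S_j-\sum_Q\d_{M_Q}K_Q(F_Q,\rho)\Big\|\le C\eta(N+|\rho|^2),\label{eq:freezeS}\\
\Big\|K(t)-\sum_QK_Q(F_Q)\Big\|\le C\eta N.\label{eq:freeze0}
\end{gather}
The difference in \eqref{eq:freezeK} is a scalar plus a sum of operators, each acting on at most $(2R+1)^\nu$ sites, whose norms add up to at most $C\eta N$.
\end{lemma}

\begin{proof}
We make three replacements in $\K$ and in $\sum_jM_j\cdot S_j$.

First, we replace $H_\Lambda$ by $\sum_QH_Q$. By \eqref{eq:cut}, this changes at most $CN/\ell\le C\eta N$ bounded terms.

Second, on each box we replace $(Dq)_j$ and $F_j$ by $F_Q$, and $M_j$ by $M_Q$, keeping $\rho$ fixed. These quantities change by $O(\ell/L)=O(\eta)$. Each term coming from $W_j$ then changes by $O(\eta)$, and each scalar term by $O(\eta(1+|\rho_j|))$.

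Third, we replace $\Phi$ by $\Phi_Q$. By Proposition~\ref{prop:limit}(1) with $\beta=2\theta$, this is a scalar change of size $O(\eta(1+|\rho_j|))$ at each site.

In view of \eqref{eq:dM}, this proves \eqref{eq:freezeK}, \eqref{eq:freezeS} and the last assertion. For $\rho=0$, \eqref{eq:freezeK} shows that $K(t)-\sum_QK_Q(F_Q)$ is within $C\eta N$ of a scalar. Both operators have spectral infimum zero, so this scalar is $O(\eta N)$. This gives \eqref{eq:freeze0}.
\end{proof}

\subsection{Coercivity of the relative energy}

\begin{lemma}\label{lem:coercive}
For $L$ large, and all $t$ and $y$,
\[
c\big(K(t)+|\rho|^2\big)-C\big(L^{-2}|X|^2+\eta N\big)\le\K\le C\big(K(t)+|\rho|^2+\eta N\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:freezeK}, \eqref{eq:energy} and \eqref{eq:freeze0},
\begin{equation}\label{eq:semiconvex}
\tfrac12K(t)-C(|\rho|^2+\eta N)\le\K\le\tfrac32K(t)+C(|\rho|^2+\eta N).
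\end{equation}
It suffices to prove the G\aa rding type inequality
\begin{equation}\label{eq:garding}
\K\ge\tfrac{c_0}2|\rho|^2-C\big(L^{-2}|X|^2+\eta N\big).
\end{equation}
Indeed, a convex combination of the two lower bounds, with a small weight on \eqref{eq:semiconvex}, then gives the lemma.

Fix $t$ and $y$. Let $\delta>0$ be small, and let $L$ be so large that $\ell\le\delta^2L$. Until $\delta$ is chosen, constants do not depend on it. Partition $\Lambda$ into large boxes $\mathcal Q$ with sides between $\delta L$ and $3\delta L$, and subdivide these into a fine partition. Let $\Gamma$ be the set of sites on the faces of the large boxes, and set
\[
Y=\{j:\dist(j,\Gamma)\le4\delta^2L\},\qquad\chi_j=\min\Big(1,\frac{\dist(j,\Gamma)}{\delta^2L}\Big),\qquad\tilde\rho=D(\chi X).
\]
We have $|Y|\le C\delta N$. By averaging over the translations of $\Lambda$, we can place the partition so that $\sum_{j\in Y}|\rho_j|^2\le C\delta|\rho|^2$.

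Every small box on which $\tilde\rho\ne\rho$ is contained in $Y$. Moreover, $|\tilde\rho_j|\le|\rho_j|+C|X_j|/(\delta^2L)$. Hence
\begin{equation}\label{eq:layer}
\sum_{j\in Y}\big(|\rho_j|^2+|\tilde\rho_j|^2\big)\le C\mathcal R,\qquad\mathcal R:=(\delta+\eta)|\rho|^2+\delta^{-4}L^{-2}|X|^2+\eta N.
\end{equation}
In particular, $\big||\tilde\rho|^2-|\rho|^2\big|\le C\mathcal R$.

Let $F_{\mathcal Q}$ be the value of $F_j$ at some site of $\mathcal Q$. For $Q\subset\mathcal Q$, we have $|F_Q-F_{\mathcal Q}|\le C\delta$. The range of $\mathbf F$ is compact, so the segment $[F_Q,F_{\mathcal Q}]$ lies in $\OO$ for small $\delta$. We now estimate
\begin{align*}
\K&\ge\sum_Q\Theta_Q(F_Q,\rho)-C\mathcal R&&\text{by \eqref{eq:freezeK},}\\
&\ge\sum_Q\Theta_Q(F_Q,\tilde\rho)-C\mathcal R&&\text{by \eqref{eq:layer} and the first bound in \eqref{eq:Theta},}\\
&\ge\sum_{\mathcal Q}\sum_{Q\subset\mathcal Q}\Theta_Q(F_{\mathcal Q},\tilde\rho)-C\mathcal R&&\text{by the second bound in \eqref{eq:Theta},}\\
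&\ge\sum_{\mathcal Q}\Theta_{\mathcal Q}(F_{\mathcal Q},\tilde\rho)-C\mathcal R&&\text{by \eqref{eq:additive} and Proposition~\ref{prop:limit}(1).}
\end{align*}
Since $\chi X$ vanishes on $\Gamma$, the restriction of $\tilde\rho$ to $\mathcal Q$ is the strain of $\chi X|_{\mathcal Q}$ on the torus~$\mathcal Q$. By (M), the last sum is at least $c_0|\tilde\rho|^2$. So $\K\ge c_0|\rho|^2-C\mathcal R$. We obtain \eqref{eq:garding} by choosing first $\delta$ and then $L_0$ so that $C(\delta+\eta)\le c_0/2$.
\end{proof}

\subsection{Time averages of the stress}

\begin{lemma}\label{lem:average}
For every admissible evolution and $0\le t\le t_*$,
\[
\Big|\int_0^t\sum_jM_j\cdot\<S_j\>\,ds\Big|\le CN\int_0^t\E(s)\,ds+C\eta NL,
\]
where $C$ depends on $\mathbf M$ only through its $C^1$ norm.
\end{lemma}

\begin{proof}
Fix a fine partition, and set $G(t)=\sum_QG_Q(F_Q(t),M_Q(t))$. By Proposition~\ref{prop:key}, $\|G\|\le CN$ and $\|\dot G\|\le CN/L$. The last assertions of Lemma~\ref{lem:freeze} and of Lemma~\ref{lem:local}(1) give
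\[
\Big\|[G,\K]-\sum_Q\big[G_Q(F_Q,M_Q),K_Q(F_Q,\rho)\big]\Big\|\le C\eta N.
\]
We combine this with \eqref{eq:freezeS}, apply \eqref{eq:stress} on each box, and use \eqref{eq:freeze0}. For every $y$, we obtain
\[
\pm\Big(\sum_jM_j\cdot S_j+i[G,\K]\Big)\le C\big(K(t)+|\rho|^2+\eta N\big).
\]
We now take expectations and integrate in time. By \eqref{eq:ehrenfestG},
\[
\Big|\int_0^t\<i[G,\K]\>\,ds\Big|\le2\eps\sup\|G\|+\eps LT\sup\|\dot G\|\le CN\le C\eta NL.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The relative energy is
\[
\mathcal H(t)=\big\<\tfrac12|\Xi|^2+\K\big\>=\<H^\eps\>-p\cdot\<P\>+\tfrac12|p|^2-\sum_j\big(\Phi(F_j)+\Phi'(F_j)\cdot\<\rho_j\>\big).
\]
Energy conservation and \eqref{eq:ehrenfest} give
\begin{align*}
\dot{\mathcal H}&=-\dot p\cdot\<\Xi\>+Dp\cdot\<\sigma\>-\sum_j\dot F_j\cdot\big(\Phi'(F_j)+\Phi''(F_j)\<\rho_j\>\big)-\Phi'(F)\cdot D\<\Xi\>\\
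&=\sum_j\dot F_j\cdot\<S_j\>-\big(\dot p+D^*\Phi'(F)\big)\cdot\<\Xi\>+(Dp-\dot F)\cdot\<\sigma\>.
\end{align*}
By \eqref{eq:consist}, the last two terms are bounded by $CL^{-2}N(1+\E)$. For the first one, we use Lemma~\ref{lem:average} with $\mathbf M=\d_\tau\mathbf F$, so that $\dot F_j=M_j/L$. This yields
\[
\mathcal H(t)\le\mathcal H(0)+\frac{CN}L\int_0^t\E\,ds+C\eta N.
\]
By \eqref{eq:ehrenfest}, we also have $\frac d{dt}\<L^{-2}|X|^2\>\le N\E/L$. Finally, Lemma~\ref{lem:coercive} gives
\[
N\E(t)\le C\mathcal H(t)+C'\big(\<L^{-2}|X|^2\>+\eta N\big),\qquad\mathcal H(0)\le CN(\E(0)+\eta).
\]
Altogether,
\[
\E(t)\le C(\E(0)+\eta)+\frac CL\int_0^t\E(s)\,ds.
\]
Since $t\le LT$, Gronwall's lemma completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:obs}}\label{sec:proof-obs}

\subsubsection{Light variables}
Fix a fine partition, and let $A_j^Q$ be the translates of $A$ on the torus $Q$. By Lemma~\ref{lem:susc} and \eqref{eq:freeze0},
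\[
\sum_Q\sum_{j\in Q}\big|\<A_j^Q\>-\omega_{Q,F_Q}(A)\big|^2\le C\sum_Q\<K_Q(F_Q)\>\le CN(\E(t)+\eta).
\]
We have $A_j^Q=A_j$ except for at most $CN/\ell$ sites, each of which contributes a bounded amount. By Proposition~\ref{prop:limit}(2), $|\omega_{Q,F_Q}(A)-\omega_{F_j}(A)|^2\le C\eta$ for $j\in Q$. Theorem~\ref{thm:main} now gives the first estimate.

\subsubsection{Heavy variables}
We argue by duality. Let $Z=(Z^\ac,Z^\op)$ solve the linearized system
\[
\d_\tau^2Z^\ac=\dive\big(\Phi''(\mathbf F)\mathbf M\big)^\ac,\qquad\big(\Phi''(\mathbf F)\mathbf M\big)^\op=0,\qquad\mathbf M=(\nabla Z^\ac,Z^\op),
\]
with $(Z^\ac,\d_\tau Z^\ac)$ equal to $(\varphi,0)$ or to $(0,\varphi)$ at $\tau=t/L$. By Proposition~\ref{prop:limit}(3), we can eliminate $Z^\op$. What remains is a linear wave system with smooth coefficients, whose spatial part is symmetric and strongly elliptic. The usual energy estimates give a smooth solution on $[0,T]\times\T^\nu$, with bounds independent of $t$ and~$L$.

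Set $z_j(s)=(LZ^\ac,Z^\op)(s/L,j/L)$. As in \eqref{eq:consist}, we have
\[
Dz=M+O(L^{-1}),\qquad\ddot z+D^*\big(\Phi''(F)M\big)=O(L^{-2})
\]
at each site. Consider $\mathcal S=z\cdot\<\Xi\>-\dot z\cdot\<X\>$, which vanishes at time zero. By \eqref{eq:ehrenfest} and \eqref{eq:consist},
\begin{align*}
\dot{\mathcal S}&=-Dz\cdot\<\sigma-\Phi'(F)\>-z\cdot\big(\dot p+D^*\Phi'(F)\big)-\ddot z\cdot\<X\>\\
&=-\sum_jM_j\cdot\<S_j\>+O\big(L^{-1}N(1+\E)\big).
\end{align*}
Here we used $|z_j|\le CL$ and $\sum_j|\<X_j\>|\le LN\sqrt\E$. Lemma~\ref{lem:average} and Theorem~\ref{thm:main} yield
\[
|\mathcal S(t)|\le CLN(\E(0)+\eta).
\]
On the other hand, the optical components contribute at most $CN\sqrt{\E(t)}$ to $\mathcal S(t)$. Hence
\[
\frac{\mathcal S(t)}{LN}=\frac1N\sum_j\Big(Z^\ac(\tfrac tL,\tfrac jL)\cdot\<\Xi_j^\ac\>-\d_\tau Z^\ac(\tfrac tL,\tfrac jL)\cdot\frac{\<X_j^\ac\>}L\Big)+O\Big(\frac{1+\E(t)}L\Big).
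\]
The two choices of $Z$ give the second estimate.\qed

\end{document}
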